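\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\bra}[1]{\langle #1\rangle}

\title[SPECTRAL PROJECTIONS FOR ALMOST EVERY FLAT METRIC]
{$L^p$ ESTIMATES FOR SPECTRAL PROJECTIONS AND SCHR\"ODINGER GROUPS
FOR ALMOST EVERY FLAT METRIC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ball multiplier; eigenfunction expansions; Schr\"odinger group;
spectral multipliers}
\subjclass[2020]{42B15, 42B08, 35Q41, 35P10}

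\begin{document}

\begin{abstract}
By Fefferman's theorem on the ball multiplier, the Laplace eigenfunction
expansion of an $L^p$ function on a flat torus of dimension $n\ge2$ may
diverge in $L^p$ whenever $p\ne2$. We prove that, once the function is
fixed, the expansion converges in $L^p$ for almost every flat metric,
provided that
\begin{equation*}
  \frac43<p<8\quad(n=2),\qquad \frac{2n}{n+1}<p<4\quad(n\ge3).
\end{equation*}
In every dimension this covers the whole range of the former disc
conjecture. For $p\le 2n/(n+1)$, and for $p>8$, we construct a function
whose expansion diverges for all flat metrics. In the plane, only $p=8$
is left undecided.

We also find, for all $n$ and $p\ge2$, the exact growth exponent in $L^p$
of the frequency localized Schr\"odinger group, averaged over the metric.
The exponent is zero for $2\le p\le4$.
\end{abstract}

\maketitle

\section{Introduction}

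Let $L$ be a nonnegative self--adjoint operator on a space of homogeneous
type of dimension $n$. Under mild conditions on the heat kernel, Bui,
D'Ancona and Nicola \cite{BDN} proved that
\begin{equation}\label{eq:BDN}
  \|e^{-itL}\varphi(\theta L)f\|_p\les(1+\theta^{-1}|t|)^{s}\|f\|_p,
  \qquad s=n\Big|\frac12-\frac1p\Big|,
\end{equation}
for smooth cutoffs $\varphi$. The corresponding endpoint Sobolev estimate
is due to Chen, Duong, Li and Yan \cite{CDLY}. Already for the euclidean
Laplacian the theory meets two obstructions: the exponent $s$ cannot be
lowered, and, even for $t=0$, the cutoff cannot be replaced by the
characteristic function of an interval.

The second obstruction concerns the most basic question in the subject,
namely whether the spectral expansion of an $L^p$ function converges in
$L^p$. For $-\Delta$ on $\R^n$, $n\ge2$, the \emph{disc conjecture}
predicted convergence for
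\begin{equation}\label{eq:herz}
  \frac{2n}{n+1}<p<\frac{2n}{n-1},
\end{equation}
which is the correct range for radial functions \cite{Herz}. Fefferman
\cite{F71} disproved the conjecture for every $p\ne2$, and his
counterexample can be transplanted to any compact Riemannian manifold
\cite{KST}. Positive results have since been obtained by smoothing the
cutoff, which leads to the Bochner--Riesz problem (see \cite{CS,Cor79} and
the survey \cite{Sogge}), or by replacing $L^p$ with a mixed norm space
\cite{Cor89,Mock}.

In this paper we keep both the sharp cutoff and the space $L^p$. Instead,
we fix the function and let the metric vary. It turns out that Fefferman's
phenomenon then occurs only for an exceptional set of metrics.

Throughout, $n\ge2$, $\cP$ is the cone of real positive definite symmetric
$n\times n$ matrices, $d=n(n+1)/2$ is its dimension, and $dA$ is Lebesgue
measure on $\cP$. For $A\in\cP$ we write
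\begin{equation*}
  Q_A(\xi)=\bra{A\xi,\xi},\qquad L_A=-\operatorname{div}(A\nabla),\qquad
  S^A_R=1_{[0,R]}(L_A),
\end{equation*}
both on $\R^n$ and on $\T^n=\R^n/2\pi\Z^n$. The $L_A$ are the Laplacians
of the translation invariant metrics, and on the torus
\begin{equation*}
  S^A_Rf(x)=\sum_{Q_A(k)\le R}\widehat f(k)e^{ik\cdot x}.
\end{equation*}
We set
\begin{equation*}
  p_*=\frac{2n}{n+1},\qquad
  p^*=\begin{cases}8,&n=2,\\4,&n\ge3.\end{cases}
\end{equation*}
Our main result is the following.

\begin{thm}\label{the:first}
\begin{enumerate}[(i)]
\item Let $p_*<p<p^*$ and $f\in L^p(\T^n)$. Then
\begin{equation}\label{eq:conv}
  \lim_{R\to\infty}\|S^A_Rf-f\|_p=0
\end{equation}
for almost every $A\in\cP$. In fact, the set of $A$ for which
\eqref{eq:conv} fails has Hausdorff dimension less than $d$.
\item Let $1\le p\le p_*$ or $8<p<\infty$. Then there is $f\in L^p(\T^n)$
such that $\sup_R\|S^A_Rf\|_p=\infty$ for every $A\in\cP$.
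\end{enumerate}
\end{thm}

\begin{rem}
The interval $(p_*,p^*)$ is strictly larger than \eqref{eq:herz}. It is
not symmetric under duality, since a function dual to $S^A_Rf$ depends on
$A$. The lower endpoint is sharp in every dimension, and the upper one is
sharp in the plane. We do not settle the cases $n=2$, $p=8$ and $n\ge3$,
$4\le p\le8$.
\end{rem}

\begin{rem}
The exceptional set has to depend on $f$. Indeed, by \cite{F71},
transference and the uniform boundedness principle, each $A$ is
exceptional for some $f\in L^p(\T^n)$ when $p\ne2$.
\end{rem}

Theorem \ref{the:first}(i) comes from an estimate in which the spectral
parameter may be chosen after the metric. From now on $\cA$ is an
arbitrary compact subset of $\cP$ with nonempty interior, and constants
may depend on it.

\begin{thm}\label{the:second}
Let $p_*<p<p^*$ and $q=\max(2,p)$. Then
\begin{equation}\label{eq:main}
  \Big(\int_{\cA}\ \sup_{R>0}\|S^A_Rf\|_p^q\,dA\Big)^{1/q}\les\|f\|_p
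\end{equation}
for all $f\in\mathscr S(\R^n)$, and for all $f\in L^p(\T^n)$.
\end{thm}

Averaging over the metric also affects the first obstruction. Define
\begin{equation*}
  s(p)=\sum_{j=1}^n\Big(\frac12-\frac{j+1}p\Big)_+ .
\end{equation*}
In particular $s(p)=0$ for $2\le p\le4$, whatever the dimension.

\begin{thm}\label{the:third}
Let $2\le p<\infty$ and $\varphi\in C_c^\infty(\R)$. For $t\in\R$ and
$\theta>0$ put $\tau=2+\theta^{-1}|t|$. Then on $\R^n$ we have
\begin{equation*}
  \Big(\int_\cA\|e^{-itL_A}\varphi(\theta L_A)f\|_p^p\,dA\Big)^{1/p}
  \les\tau^{s(p)}(\log\tau)^{1/p}\|f\|_p .
\end{equation*}
If $\varphi=1$ near $0$, the exponent $s(p)$ cannot be lowered.
\end{thm}

The proof of Theorem \ref{the:second} has two parts. We first estimate a
single dyadic layer of the multiplier, of thickness $1/N$, with a loss
$N^\ep$. We then remove the loss. For a fixed metric the second step is
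impossible, by Fefferman's theorem. On average it succeeds for the
following reason. However $R=R(A)$ is chosen, many of the ellipsoids
$\{Q_A=R(A)\}$ may pass through one given point, but few can pass through
two given points. Away from one distinguished point the layers are
therefore small in mean square, while near that point they add up to a
Marcinkiewicz multiplier.

Several ingredients come from earlier work. Averages over ellipses were
used for distance problems by Hofmann and Iosevich \cite{HI}, and our two
point estimate is the transversality behind the projection theorems of
Marstrand and Kaufman \cite{Kau}. The estimate at $p_*$ combines
Fefferman's localization \cite{F73} with an interpolation modelled on
Stein's spherical maximal theorem \cite{St76}. The estimate at $p=8$ uses
the decomposition of Bourgain and Guth \cite{BG}. For Theorem
\ref{the:third} we pass to an extension operator, as in Rogers
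\cite{Rog}. The relevant surface is the quadratic Veronese surface, whose
restriction theory was studied in \cite{BL,Ob}, and we use the classical
positivity argument at even exponents.

All proofs are contained in Section \ref{sec:proof}. Section
\ref{sec:appl} gives consequences for spherical summation on $\R^n$,
multipliers of bounded variation, rotated ellipses, Bochner--Riesz means
and the Schr\"odinger equation.

\section{Proof of the theorems}\label{sec:proof}

We write $D=-i\nabla$. The letter $\Xi$ denotes a ball of radius $1/4$
centered on the unit sphere. For $\xi,\eta\in\Xi$ we have
\begin{equation}\label{eq:polar}
  Q_A(\xi)-Q_A(\eta)=\bra{A(\xi-\eta),\xi+\eta},\qquad|\xi+\eta|\ge3/2 .
\end{equation}
The linear functional $A\mapsto\bra{Av,w}$ on symmetric matrices has norm
comparable to $|v||w|$. In particular
$|\xi\otimes\xi-\eta\otimes\eta|\simeq|\xi-\eta|$ on $\Xi$.

\subsection{Estimate for the Schr\"odinger group}

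\begin{prop}\label{pro:schr}
Let $b\in C_c^\infty(\R^n)$ and $2\le p<\infty$. Then for all $t\in\R$
\begin{equation*}
  \int_\cA\|e^{-itL_A}b(D)f\|_p^p\,dA
  \les(2+|t|)^{ps(p)}\log(2+|t|)\,\|f\|_p^p .
\end{equation*}
\end{prop}

\begin{proof}
We may take $t\ge2$. The kernel of $e^{-itL_A}b(D)$ is $O(t^{-n/2})$, and
it is $O_M(|x|^{-M})$ for $|x|\ge Ct$. Hence the $L^\infty$ operator norm
is $O(t^{n/2})$, and $s(\infty)=n/2$. As a function of $1/p$, $s(p)$ is
affine between consecutive even values of $p$, and for $p\ge2n+2$. By
interpolation it is enough to treat $p=2m$ with $m$ a positive integer.

Split $f$ over cubes of side $t$. The decay of the kernel, and that of
$\check b$, reduce the claim to
\begin{equation}\label{eq:local}
  \int_\cA\int_{|x|\le Ct}|e^{-itL_A}h|^{2m}\,dx\,dA
  \les t^{2ms(2m)}\log t\,\|h\|_{2m}^{2m}
\end{equation}
for $h$ supported in $|y|\le Ct$. Put $g(z)=h(tz)$ and
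$P(z)=(z\otimes z,z)$. For $Y=(B,\beta)$, with $B$ symmetric and
$\beta\in\R^n$, define
\begin{equation*}
  Eg(Y)=\int e^{it\bra{Y,P(z)}}g(z)\,dz .
\end{equation*}
The explicit kernel of $e^{-itL_A}$ gives
$|e^{-itL_A}h(x)|\simeq t^{n/2}|Eg(B,\beta)|$, where $B=A^{-1}/4$ and
$\beta=-2Bx/t$. Since
\begin{equation*}
  2ms(2m)=nm-n-\sum_{j=1}^n\min(j,m-1),
\end{equation*}
estimate \eqref{eq:local} will follow from
\begin{equation}\label{eq:ext}
  \int_{|Y|\le C}|Eg|^{2m}dY
  \les t^{-n-\sum_j\min(j,m-1)}\log t\,\|g\|_{2m}^{2m}.
\end{equation}

Let $V_C$ be the set of $(z_1,\dots,z_{2m})$ such that all $|z_i|\le C$ and
\begin{equation*}
  \Big|\sum_{i\le m}P(z_i)-\sum_{i>m}P(z_i)\Big|\le C/t .
\end{equation*}
We majorize $1_{\{|Y|\le C\}}$ by a Schwartz function with compactly
supported Fourier transform and expand the power. The left side of
\eqref{eq:ext} is then bounded by a multiple of
\begin{equation*}
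  \int_{V_C}\prod_i|g(z_i)|\le\int_{V_C}|g(z_1)|^{2m},
\end{equation*}
by the arithmetic--geometric mean inequality and symmetry. Translating all
the $z_i$ by the same vector of length at most $1$ maps $V_C$ into some
$V_{C'}$. Hence every slice $\{z_1=\mathrm{const}\}$ of $V_C$ has measure
$O(|V_{C'}|)$, and it remains to bound $|V_{C'}|$.

Let $\gamma(z)=e^{-|z|^2}$. Expanding the power again, now with a positive
integrand, we get
$|V_{C'}|\les\int e^{-|Y|^2}|E\gamma(Y)|^{2m}dY$. If $\lambda_j$ are the
eigenvalues of $B$, and $\beta_j$ the coordinates of $\beta$ in an
orthonormal eigenbasis, then
\begin{equation*}
  |E\gamma(Y)|=\pi^{n/2}\prod_j(1+t^2\lambda_j^2)^{-1/4}
  \exp\Big(-\frac{t^2\beta_j^2}{4(1+t^2\lambda_j^2)}\Big).
\end{equation*}
Thus $\int|E\gamma|^{2m}d\beta\simeq t^{-n}\prod_j(1+t|\lambda_j|)^{1-m}$.
Order the eigenvalues by increasing modulus. Their density under $dB$ is a
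multiple of
$\prod_{i<j}|\lambda_i-\lambda_j|\les\prod_j|\lambda_j|^{j-1}$. Therefore
\begin{equation*}
  |V_{C'}|\les t^{-n}\prod_{j=1}^n\int_0^\infty
  e^{-\lambda^2}(1+t\lambda)^{1-m}\lambda^{j-1}d\lambda .
\end{equation*}
The $j$-th integral is $O(t^{-\min(j,m-1)})$, with an additional factor
$\log t$ only when $j=m-1$. This proves \eqref{eq:ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:third}]
By scaling we may take $\theta=1$. There is $b\in C_c^\infty$ with
$\varphi(L_A)=\varphi(L_A)b(D)$ for all $A\in\cA$, and the operators
$\varphi(L_A)$ are uniformly bounded on $L^p$. The estimate thus follows
from Proposition \ref{pro:schr}.

To see that it is sharp, fix an interior point $A_0$ of $\cA$ and a
Schwartz function $F\neq0$ with spectrum close to $0$, and let
$f=e^{itL_{A_0}}F$ with $t$ large. Then
$\|f\|_p\les t^{-n(1/2-1/p)}$. For $0\le r\le n$, the set of $A\in\cA$
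such that $A-A_0$ has $r$ eigenvalues of size $O(1/t)$ has measure
$\gtrsim t^{-r(r+1)/2}$. In an eigenbasis of $A-A_0$, with eigenvalues
$\lambda_j$, Plancherel's theorem gives
$\|x_je^{-itL_A}f\|_2\les1+t|\lambda_j|$. For such $A$, half of the $L^2$
mass of $e^{-itL_A}f$ therefore lies in a box of volume $O(t^{n-r})$, and
$\|e^{-itL_A}f\|_p\gtrsim t^{-(n-r)(1/2-1/p)}$. Any admissible exponent is
thus at least
\begin{equation*}
  r\Big(\frac12-\frac1p\Big)-\frac{r(r+1)}{2p}
  =\sum_{j=1}^r\Big(\frac12-\frac{j+1}p\Big).
\end{equation*}
The maximum over $r$ is $s(p)$.
\end{proof}

\subsection{Estimates for a single layer}

Let $\psi\in C_c^\infty(\R)$, $b\in C_c^\infty(\Xi)$ and $N\ge2$. We set
\begin{equation*}
  T^{A,R}_N=\psi\big(N(R-Q_A(D))\big)\,b(D).
\end{equation*}

\begin{prop}\label{pro:layer}
Let $p\in\{p_*,p^*\}$ and $q=\max(2,p)$. For every $\ep>0$,
\begin{equation}\label{eq:layer}
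  \Big(\int_\cA\sup_R\|T^{A,R}_Nf\|_p^q\,dA\Big)^{1/q}\les N^\ep\|f\|_p .
\end{equation}
For $\psi$ supported in a fixed interval, the constant is at most a
multiple of $\|\psi\|_{C^M}$, for some $M=M(\ep,n)$.
\end{prop}

We treat the three exponents separately, and we may assume that $N$ is
large. The dependence on $\psi$ will be clear from the proofs.

\begin{proof}[Proof for $p=4$]
By Fourier inversion,
\begin{equation*}
  \sup_R\|T^{A,R}_Nf\|_4\les\int|\widehat\psi(s)|\,
  \|e^{-isNL_A}b(D)f\|_4\,ds .
\end{equation*}
Since $s(4)=0$, Minkowski's inequality and Proposition \ref{pro:schr}
give the claim.
\end{proof}

\begin{proof}[Proof for $p=p_*$]
For $h$ supported in $\Xi$ let $H_t(A)=\int h(\xi)e^{itQ_A(\xi)}d\xi$.
Clearly $\|H_t\|_\infty\le\|h\|_1$. Majorizing $1_\cA$ by a Schwartz
function with compactly supported Fourier transform, we also have
\begin{equation*}
  \int_\cA|H_t|^2dA\les
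  \iint_{|t||\xi\otimes\xi-\eta\otimes\eta|\le1}|h(\xi)h(\eta)|\,d\xi\,d\eta
  \les(1+|t|)^{-n}\|h\|_2^2 .
\end{equation*}
By interpolation,
$\|H_t\|_{L^n(\cA)}\les(1+|t|)^{-1}\|h\|_{n/(n-1)}$. If $h\ge0$, a similar
majorization in one variable gives
\begin{equation*}
  \sup_R\int_{|Q_A-R|\le C/N}h\les\frac1N\int_{-N}^N|H_t(A)|\,dt .
\end{equation*}
We apply this to $h=|b\widehat g|^2$ and integrate in $A$. As
$p'=2n/(n-1)$, the Hausdorff--Young inequality yields
\begin{equation}\label{eq:restr}
  \int_\cA\sup_R\|T^{A,R}_Ng\|_2^2\,dA\les\frac{\log N}N\|g\|_p^2 .
\end{equation}

Now split $f=\sum_If_I$ over the cubes $I$ of a grid of side $N$. Outside
the ball of radius $N^{1+\ep}$, the kernel of $T^{A,R}_N$ has $L^1$ norm
$O(1)$. Since $n(1/p-1/2)=1/2$, H\"older's inequality on the enlarged
cubes gives
\begin{equation*}
  \sup_R\|T^{A,R}_Nf\|_p^p\les\|f\|_p^p+N^{C\ep}\sum_I
  \Big(N^{1/2}\sup_R\|T^{A,R}_Nf_I\|_2\Big)^p .
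\end{equation*}
We take the norm in $L^{2/p}(\cA)$, use the triangle inequality, and apply
\eqref{eq:restr} to each $f_I$.
\end{proof}

The planar estimate rests on the fact that three points determine a
centered ellipse.

\begin{lem}\label{lem:three}
Let $n=2$, and let $\xi_1,\xi_2,\xi_3\in\Xi$ have mutual distances
$\gtrsim a$, where $a\ge N^{-1/2}$. For large $N$, the set of $A\in\cA$
such that
\begin{equation*}
  |Q_A(\xi_i)-Q_A(\xi_j)|\les1/N\qquad\text{for all }i,j
\end{equation*}
has measure $O(N^{-2}a^{-3})$.
\end{lem}

\begin{proof}
Suppose that the set contains some $A$. The map
$\xi\mapsto(Q_A(\xi),\arg\xi)$ is bi-Lipschitz on $\Xi$, and $a\gg1/N$.
Hence $|\xi_i\wedge\xi_j|\gtrsim a$ for $i\ne j$. Regard
$X_i=\xi_i\otimes\xi_i$ as vectors in $\R^3$. By Vandermonde's formula,
\begin{equation*}
  |(X_2-X_1)\wedge(X_3-X_1)|\gtrsim|\det(X_1,X_2,X_3)|
  \simeq\prod_{i<j}|\xi_i\wedge\xi_j|\gtrsim a^3 .
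\end{equation*}
Our set is bounded and lies in the two slabs
$|\bra{A,X_i-X_1}|\les1/N$, $i=2,3$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:layer} for $n=2$, $p=8$]
We may assume $R\simeq1$, since otherwise the operator vanishes. For a
dyadic square $\omega$ in frequency space put
\begin{equation*}
  f_\omega=1_\omega(D)b(D)f,\qquad
  g_\omega=\psi(N(R-Q_A(D)))f_\omega .
\end{equation*}
For the squares of any given size,
\begin{equation}\label{eq:orth}
  \sum_\omega\|f_\omega\|_8^8\les\|f\|_8^8 .
\end{equation}
Indeed, for smooth cutoffs this follows by interpolation between $L^2$ and
$L^\infty$, and the operators $1_\omega(D)$ are uniformly bounded on $L^8$.

\emph{Step 1: reduction to separated triples.} Fix a large power of two
$K$, and divide a square $\omega$ of side $a$ into $K^2$ children of side
$a/K$. At a given point $x$, call a child $\omega'$ significant if
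$|g_{\omega'}(x)|$ is at least $K^{-2}$ times the largest of these values.
Either there are at most $18$ significant children, or three of them are
at mutual distance at least $a/K$. Thus
\begin{equation*}
  |g_\omega|\le19\max_{\omega'}|g_{\omega'}|
  +K^4\max_{\omega_1,\omega_2,\omega_3}
  |g_{\omega_1}g_{\omega_2}g_{\omega_3}|^{1/3},
\end{equation*}
where the last maximum is over such separated triples of children. We
iterate from side $1$ until the side is at most $N^{-1/2}$. The factors
$19$ accumulate to $O(N^\ep)$ if $K$ is large in terms of $\ep$.

For a square of the last generation we have
$\|g_\omega\|_8\les\|f_\omega\|_8$. This is because the multiplier, cut
off smoothly at scale $N^{-1/2}$, is a bump function adapted to an
$N^{-1}\times N^{-1/2}$ rectangle. There are $O(\log N)$ generations. By
\eqref{eq:orth}, it is therefore enough to prove that
\begin{equation}\label{eq:tri}
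  \int_\cA\sup_R\int|g_{\omega_1}g_{\omega_2}g_{\omega_3}|^{8/3}dx\,dA
  \les N^{C\ep}\sum_{i=1}^3\|f_{\omega_i}\|_8^8+N^{-10}\|f\|_8^8
\end{equation}
for separated children of a square $\omega$ of side $a\ge N^{-1/2}$.

\emph{Step 2: localization.} Fix $\xi_\omega\in\omega\cap\Xi$. Divide $\cA$
into $O(1/a)$ sets $\cA_e$, such that on $\cA_e$ the direction of
$A\xi_\omega$ is within $a$ of the unit vector $e$. Fix $e$, and tile the
plane by $N\times Na$ rectangles $U$ with long side parallel to $e$.

Choose smooth cutoffs $\chi_i$ at scale $a$, equal to $1$ on
$\omega_i\cap\operatorname{supp}b$, with supports contained in $\Xi$ and
at mutual distance $\gtrsim a$. Let $m_i=\psi(N(R-Q_A))\chi_i$, so that
$g_{\omega_i}=m_i(D)f_{\omega_i}$. For $A\in\cA_e$ we have
$\partial_{e^\perp}Q_A=O(a)$ on the support of $\chi_i$. Since $Na^2\ge1$,
it follows that
\begin{equation*}
  |\partial_e^j\partial_{e^\perp}^lm_i|\les N^j(Na)^l .
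\end{equation*}
Hence, outside the $N^\ep$-dilate of the rectangle centered at the origin,
the kernel of $m_i(D)$ has $L^1$ norm $O_M(N^{-M})$. Put
$h_{i,U}=m_i(D)(1_Uf_{\omega_i})$. Up to an error which is absorbed by the
last term of \eqref{eq:tri}, H\"older's inequality gives
\begin{equation}\label{eq:close}
  \int|g_{\omega_1}g_{\omega_2}g_{\omega_3}|^{8/3}
  \les N^{C\ep}\sum_{(U_1,U_2,U_3)}\ \prod_{i=1}^3\|h_{i,U_i}\|_8^{8/3}.
\end{equation}
The sum is over the triples whose $CN^\ep$-dilates have a common point.
Each rectangle belongs to $O(N^{C\ep})$ such triples.

\emph{Step 3: integration in $A$.} The spectrum of $h=h_{i,U}$ lies in the
$O(1/N)$-neighborhood of an arc of an ellipse of length $O(a)$. The
Stein--Tomas theorem \cite{Tom,St93} gives
$\|h\|_6\les N^{-1/2}\|h\|_2$, and the Cauchy--Schwarz inequality gives
$\|h\|_\infty\les(a/N)^{1/2}\|h\|_2$. Thus
$\|h\|_8^8\les aN^{-4}\|h\|_2^8$.

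Let $\mu_{i,U}=\int_U|f_{\omega_i}|^2$, so that
$\|h_{i,U}\|_2^2\les\mu_{i,U}$. For fixed $e$, the functions
$1_Uf_{\omega_i}$ do not depend on $A$ or $R$. If
$m_1(\xi_1)m_2(\xi_2)m_3(\xi_3)\ne0$ for some $R$, then $A$ belongs to the
set in Lemma \ref{lem:three}. By the theorems of Plancherel and Fubini,
\begin{equation*}
  \int_{\cA_e}\sup_R\prod_i\|h_{i,U_i}\|_2^2\,dA
  \les N^{-2}a^{-3}\prod_i\mu_{i,U_i}.
\end{equation*}
Combining these estimates, and using $|U|=N^2a$ and H\"older's inequality,
we obtain
\begin{equation*}
  \int_{\cA_e}\sup_R\prod_i\|h_{i,U_i}\|_8^{8/3}dA
  \les N^{-6}a^{-2}\prod_i\mu_{i,U_i}^{4/3}
  \les N^{-6}a^{-2}\sum_i\mu_{i,U_i}^4
  \les a\sum_i\int_{U_i}|f_{\omega_i}|^8 .
\end{equation*}
Summing over the triples in \eqref{eq:close} and over the $O(1/a)$
directions $e$, we get \eqref{eq:tri}.
\end{proof}

\subsection{Summation of the layers}

From now on $\psi\in C_c^\infty((1/2,2))$ is nonnegative and satisfies
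$\sum_{k\in\Z}\psi(2^kr)=1$ for $r>0$. We fix
$\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$,
and we put
\begin{equation*}
  \rho_k=2^{-3k/4}.
\end{equation*}
This radius is much larger than the thickness $2^{-k}$ of the $k$-th
layer, and much smaller than the scale $2^{-k/2}$ at which its curvature
matters.

\begin{lem}\label{lem:chain}
Let $A\in\cA$, $R\in\R$, and let $J$ be a finite interval of positive
integers. Suppose that the points $\zeta_k\in\Xi$, $k\in J$, satisfy
$|\zeta_k-\zeta_{k-1}|\le\rho_k$ whenever $k-1,k\in J$. Then
\begin{equation*}
  \sum_{k\in J}\psi\big(2^k(R-Q_A(\xi))\big)\,
  \chi\Big(\frac{\xi-\zeta_k}{\rho_k}\Big)
\end{equation*}
is an $L^p$ multiplier for $1<p<\infty$, with norm bounded in terms of
$n$, $p$ and $\cA$ only.
\end{lem}

\begin{proof}
Let $\zeta=\zeta_{\max J}$, so that $|\zeta-\zeta_k|\les\rho_k$ for all
$k\in J$. We use the affine coordinates $(\sigma,\xi')$, where
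\begin{equation*}
  \sigma=R-Q_A(\zeta)-2\bra{A\zeta,\xi-\zeta}
\end{equation*}
and $\xi'$ is the orthogonal projection of $\xi-\zeta$ onto
$(A\zeta)^\perp$. Then $R-Q_A(\xi)=\sigma-Q_A(\xi-\zeta)$.

Replace $R-Q_A(\xi)$ by $\sigma$ in the $k$-th term. The error is supported
in a box $|\sigma|\les2^{-k}$, $|\xi'|\les\rho_k$. After rescaling the box
to unit size, the error and all its derivatives are
$O(2^k\rho_k^2)=O(2^{-k/2})$. Its kernel thus has $L^1$ norm
$O(2^{-k/2})$, and the errors are summable.

We are left with
$m=\sum_{k\in J}\psi(2^k\sigma)\chi((\xi-\zeta_k)/\rho_k)$. The $k$-th
term is supported where $\sigma\simeq2^{-k}$ and $|\xi'|\les\rho_k$, and
its derivative $\partial_\sigma^j\partial_{\xi'}^\beta$ is
$O(2^{kj}\rho_k^{-|\beta|})$. Therefore
\begin{equation*}
  |\partial_\sigma^j\partial_{\xi'}^\beta m|
  \les|\sigma|^{-j}\prod_i|\xi'_i|^{-\beta_i}.
\end{equation*}
The Marcinkiewicz multiplier theorem \cite[Ch.~IV, \S6]{St70} and the
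affine invariance of multiplier norms finish the proof.
\end{proof}

The next result removes the loss in \eqref{eq:layer}. We state it for any
Borel probability measure $\nu$ on $\cA$ such that, for some
$\alpha\in(0,1]$,
\begin{equation}\label{eq:slab}
  \nu\{A:\ |\bra{Av,w}|\le\delta\}\les\delta^\alpha
  \qquad\text{for all }\delta>0,\ |v|=|w|=1 .
\end{equation}
Normalized Lebesgue measure satisfies this condition with $\alpha=1$.

\begin{prop}\label{pro:sum}
Let $1<p_1<\infty$, and let $p$ lie strictly between $2$ and $p_1$. There
is $\ep_0=\ep_0(\alpha,p,p_1)>0$ with the following property. Suppose that
$\nu$ satisfies \eqref{eq:slab}, and that \eqref{eq:layer} holds at the
exponent $p_1$, for all $\Xi$ and $b$, with $\ep=\ep_0$ and with $d\nu$ in
place of $dA$. Then \eqref{eq:main} holds at the exponent $p$ with $d\nu$
in place of $dA$, both on $\R^n$ and on $\T^n$.
\end{prop}

\begin{proof}
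For a measurable family of multipliers $m=(m^A)_{A\in\cA}$, denote by
$[m]_p$ the norm of the linear map
\begin{equation*}
  L^p(\R^n)\to L^{\max(2,p)}\big(\nu;L^p(\R^n)\big),\qquad
  f\mapsto(m^A(D)f)_A .
\end{equation*}
By Plancherel's theorem and complex interpolation,
\begin{equation}\label{eq:interp}
  [m]_2^2\le\sup_\xi\int|m^A(\xi)|^2d\nu(A),\qquad
  [m]_p\le[m]_2^{1-\vartheta}[m]_{p_1}^\vartheta,
\end{equation}
where $1/p=(1-\vartheta)/2+\vartheta/p_1$. Fix a Borel function $R(A)$.
In Steps 1--3 we prove that
\begin{equation}\label{eq:goal}
  [\,b\,1_{\{Q_A\le R(A)\}}]_p\les1,
\end{equation}
uniformly in the choice of $R(\cdot)$. Let
\begin{equation*}
  m_k^A=b\,\psi(2^k(R(A)-Q_A)),\qquad
  \Sigma_k(A)=\{\xi\in\Xi:\ |Q_A(\xi)-R(A)|\le2^{1-k}\}.
\end{equation*}
The sets $\Sigma_k(A)$ decrease with $k$, and $m_k^A$ is supported in
$\Sigma_k(A)$. The function $\sum_{k\le0}m_k^A$ stays in a bounded subset
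of $C_c^\infty$. By Fatou's lemma, it is enough to bound
$[\sum_{k=1}^{k_0}m_k]_p$ independently of $k_0$.

\emph{Step 1: choice of centers.} Put $\eta=\alpha/12$. For each
$1\le k\le k_0$ separately we run the following procedure. At the start no
matrix has a $k$-center. Suppose that there is $\zeta\in\Xi$ for which the
set
\begin{equation*}
  \{A:\ A\text{ has no $k$-center yet},\ \zeta\in\Sigma_k(A)\}
\end{equation*}
has measure greater than $2^{-\eta k}$. Then we give all its elements the
$k$-center $\zeta_k(A)=\zeta$, and repeat. The procedure stops after at
most $2^{\eta k}$ points have been used, and at that moment
\begin{equation}\label{eq:light}
  \nu\{A:\ A\text{ has no $k$-center},\ \xi\in\Sigma_k(A)\}\le2^{-\eta k}
  \qquad\text{for all }\xi\in\Xi .
\end{equation}
On the other hand, \eqref{eq:polar} and \eqref{eq:slab} give, for
$\xi,\zeta\in\Xi$ with $|\xi-\zeta|\ge\rho_k$,
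\begin{equation}\label{eq:two}
  \nu\{A:\ \xi,\zeta\in\Sigma_{k-1}(A)\}
  \les(2^{-k}/\rho_k)^\alpha=2^{-3\eta k}.
\end{equation}
Let $\chi_k^A(\xi)=\chi((\xi-\zeta_k(A))/\rho_k)$ if $A$ has a $k$-center,
and $\chi_k^A=0$ otherwise.

\emph{Step 2: away from the centers.} Fix $\xi$, and suppose that
$m_k^A(\xi)(1-\chi_k^A(\xi))\ne0$. Then either $A$ lies in the set
\eqref{eq:light}, or it lies in the set \eqref{eq:two} for one of at most
$2^{\eta k}$ points $\zeta$. Hence
$[m_k(1-\chi_k)]_2\les2^{-\eta k/2}$. By hypothesis
$[m_k]_{p_1}\les2^{\ep_0k}$, while $[m_k\chi_k]_{p_1}\les1$ by Lemma
\ref{lem:chain}. Thus \eqref{eq:interp} gives
\begin{equation*}
  [m_k(1-\chi_k)]_p\les2^{(\vartheta\ep_0-(1-\vartheta)\eta/2)k}.
\end{equation*}
This is summable if we choose $\ep_0=(1-\vartheta)\eta/4$.

\emph{Step 3: near the centers.} Given $A$, say that $k-1$ and $k$ are
linked if $A$ has both centers and
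$|\zeta_k(A)-\zeta_{k-1}(A)|\le\rho_k$. The indices for which $A$ has a
center split into maximal intervals of consecutively linked indices. If
one of these intervals $J$ begins at $k$, put
$c_k^A=\sum_{j\in J}m_j^A\chi_j^A$. Otherwise put $c_k^A=0$. Then
\begin{equation*}
  \sum_km_k\chi_k=\sum_kc_k,
\end{equation*}
and $[c_k]_{p_1}\les1$ by Lemma \ref{lem:chain}. Moreover $c_k^A$ is
uniformly bounded and is supported in $\Sigma_k(A)$.

Let $k\ge2$ and $c_k^A(\xi)\ne0$. There are two possibilities. The first
is that $A$ has no $(k-1)$-center. Since $\xi\in\Sigma_{k-1}(A)$, these
$A$ have measure $O(2^{-\eta k})$ by \eqref{eq:light}. The second is that
$|\zeta_k(A)-\zeta_{k-1}(A)|>\rho_k$. Both centers lie in
$\Sigma_{k-1}(A)$, and there are at most $2^{2\eta k}$ possible pairs of
centers. By \eqref{eq:two}, these $A$ also have measure $O(2^{-\eta k})$.
It follows that $[c_k]_2\les2^{-\eta k/2}$, and so
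$\sum_k[c_k]_p\les1$ by \eqref{eq:interp}. This proves \eqref{eq:goal}.

\emph{Step 4: all frequencies.} Let $f\in\mathscr S(\R^n)$. Since
$S^A_Rf(x)$ is continuous in $R$, the supremum of the $L^p$ norms may be
taken over rational $R$. By monotone convergence, \eqref{eq:goal} implies
\eqref{eq:main} for the operators $S^A_Rb(D)$, and by scaling for
$S^A_Rb(2^{-l}D)$, uniformly in $l\in\Z$.

Choose finitely many cutoffs $b_i$ of the above kind with
$\sum_{l,i}b_i(2^{-l}\xi)=1$ for $\xi\ne0$. Let $f_l$ be smooth
Littlewood--Paley pieces of $f$ with $b_i(2^{-l}D)f=b_i(2^{-l}D)f_l$. For
given $A$ and $R$, the function $S^A_Rf$ is the sum of a smooth low
frequency cutoff of $f$ and of $O(1)$ terms $S^A_Rb_i(2^{-l}D)f_l$. Hence
\begin{equation*}
  \int\sup_R\|S^A_Rf\|_p^q\,d\nu\les\|f\|_p^q+\sum_l\|f_l\|_p^q
  \les\|f\|_p^q ,
\end{equation*}
by the Littlewood--Paley inequality, since $q=\max(2,p)$.

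\emph{Step 5: the torus.} Let $g$ be a trigonometric polynomial, let
$\Phi\ne0$ be a Schwartz function with compact spectrum, and put
$f_\lambda=g\,\Phi(\cdot/\lambda)$. Fix $A$. Each of the finitely many
partial sums of $g$ equals $S^A_Rg$ for some $R>0$ such that the ellipsoid
$\{Q_A=R\}$ avoids the frequencies of $g$. For such $R$ and large
$\lambda$ we have $S^A_Rf_\lambda=(S^A_Rg)\Phi(\cdot/\lambda)$. For every
trigonometric polynomial $G$,
\begin{equation*}
  \lambda^{-n/p}\|G\,\Phi(\cdot/\lambda)\|_{L^p(\R^n)}
  \to c\,\|G\|_{L^p(\T^n)},
\end{equation*}
with $c>0$ independent of $G$. Fatou's lemma in $A$ now gives the estimate
for $g$. Each $S^A_R$ is continuous on $L^p(\T^n)$, so another application
of Fatou's lemma extends it to all of $L^p(\T^n)$.
\end{proof}

\subsection{Proof of Theorems \ref{the:second} and \ref{the:first}(i)}
\label{sub:proof}

The case $p=2$ is trivial. For $p\neq2$, Theorem \ref{the:second} follows
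from Propositions \ref{pro:layer} and \ref{pro:sum}, with $p_1=p_*$ or
$p_1=p^*$.

For $f\in L^p(\T^n)$ and any trigonometric polynomial $g$ we have
\begin{equation*}
  \limsup_{R\to\infty}\|S^A_Rf-f\|_p\le\sup_R\|S^A_R(f-g)\|_p+\|f-g\|_p .
\end{equation*}
Consequently, whenever \eqref{eq:main} holds for a measure $\nu$,
\eqref{eq:conv} holds for $\nu$-almost every $A$. In particular it holds
for Lebesgue almost every $A$.

We turn to the dimension of the exceptional set, which is a Borel set. By
Frostman's lemma it suffices to prove \eqref{eq:main} for every
probability measure on $\cA$ with $\nu(B(A,r))\les r^{d-\kappa}$, where
$\kappa\in(0,1/2)$ is small in terms of $n$ and $p$. Covering a slab by
$O(\delta^{1-d})$ balls of radius $\delta$, we see that \eqref{eq:slab}
holds with $\alpha=1/2$.

It remains to check \eqref{eq:layer} for $\nu$. Let $|A-A'|\le1/N$. Take
$\tilde\psi\in C_c^\infty(\R)$ equal to $1$ on a large interval, and
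$\tilde b\in C_c^\infty(\Xi)$ equal to $1$ on the support of $b$. With
$\psi_s(r)=e^{isr}\tilde\psi(r)$ we have
\begin{equation*}
  \psi(N(R-Q_A))\,b=\frac1{2\pi}\int\widehat\psi(s)
  \Big(e^{isN(Q_{A'}-Q_A)}\tilde b\Big)\psi_s(N(R-Q_{A'}))\,b\,ds .
\end{equation*}
The factor in parentheses has multiplier norm $O((1+|s|)^n)$. We average
over $A'\in B(A,1/N)$. If $A$ is distributed according to $\nu$, then $A'$
has density $O(N^\kappa)$. Proposition \ref{pro:layer}, applied to $\psi_s$
on a compact neighborhood of $\cA$, thus gives \eqref{eq:layer} for $\nu$
with the factor $N^\kappa$. Proposition \ref{pro:sum} applies as soon as
$\kappa\le\ep_0(1/2,p,p_1)$. \qed

\subsection{Proof of Theorem \ref{the:first}(ii)}

We claim that for every $\cA$ and $M$ there are $g\in C^\infty(\T^n)$ and
$R_0<\infty$ such that
\begin{equation}\label{eq:bad}
  \|g\|_p=1,\qquad\sup_{R\le R_0}\|S^A_Rg\|_p\ge M
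  \quad\text{for all }A\in\cA .
\end{equation}
Granting this, exhaust $\cP$ by increasing compact sets $\cA_i$, and
construct $f=\sum_i\delta_ig_i$ inductively. First choose
$0<\delta_i\le2^{-i}$ so small that
$\delta_i\|S^A_R\|_{p\to p}\le2^{-i}$ for all $A\in\cA_j$, $R\le R_j$ and
$j<i$. The partial sums of the smooth function $\sum_{j<i}\delta_jg_j$ are
bounded in $L^p$ by some $C_i$. Then choose $g_i$ and $R_i$ from
\eqref{eq:bad}, for $\cA_i$ and $M=(C_i+i+1)/\delta_i$. We obtain
$f\in L^p$ with $\sup_R\|S^A_Rf\|_p\ge i$ on $\cA_i$ for every $i$, as
required.

To prove \eqref{eq:bad}, it is enough to find $F\in\mathscr S(\R^n)$, a
ball $\Omega$, and a compact interval $I\subset(0,\infty)$, such that
\begin{equation}\label{eq:badR}
  \sup_{R\in I}\|S^A_RF\|_{L^p(\Omega)}>2M\|F\|_p
  \quad\text{for all }A\in\cA .
\end{equation}
Indeed, let $g_\lambda(x)=\sum_{j\in\Z^n}F(\lambda(x+2\pi j))$. Then
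$\lambda^{n/p}\|g_\lambda\|_p\to\|F\|_p$ as $\lambda\to\infty$. Moreover
$(S^A_{\lambda^2R}g_\lambda)(x/\lambda)$ is a Riemann sum for $S^A_RF(x)$,
and converges to it uniformly on $\cA\times I\times\Omega$.

\emph{The case $p\le p_*$.} Take $\widehat F=1$ on all the sets
$\{Q_A\le1\}$, $A\in\cA$. Up to a linear change of variables, $S^A_1F$ is
a multiple of $|x|^{-n/2}J_{n/2}(|x|)$, which is not in $L^p$. So
\eqref{eq:badR} holds when $\Omega$ is large.

\emph{The case $p>8$.} By considering functions on $\T^n$ that depend on
two variables only, we reduce \eqref{eq:bad} to $n=2$. Rescaling $R$, it
is enough to obtain \eqref{eq:badR} with $R=1$ for a compact set of
matrices of determinant $1$. Such a set has a $c/N$-net $\{A_j\}$ with
$O(N^2)$ elements, where $c>0$ is a small constant. Fix a nonzero
$w\ge0$ in $C_c^\infty((1,2))$, and define
\begin{equation*}
  \widehat{F_j}(\xi)=N^{3/2}\,\widehat w\big(N(Q_{A_j}(\xi)-1)\big).
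\end{equation*}
By the formula for the Schr\"odinger kernel,
\begin{equation*}
  F_j(x)=\frac{N^{1/2}}{4\pi i}\int\frac{w(s)}s
  \exp\Big(iNs+i\frac{\bra{A_j^{-1}x,x}}{4Ns}\Big)ds .
\end{equation*}
For $|x|\simeq N$, van der Corput's lemma gives $|F_j(x)|\les1$. For the
remaining $x$, integration by parts gives
$|F_j(x)|\les(N+|x|)^{-10}$. Thus $\|F_j\|_p\les N^{2/p}$.

On the other hand, $\int_{-\infty}^0\widehat w=i\int w(s)s^{-1}ds\ne0$, so
polar coordinates give $|S^{A_j}_1F_j(0)|\simeq N^{1/2}$. If
$|A-A_j|\le c/N$, the sets $\{Q_A\le1\}$ and $\{Q_{A_j}\le1\}$ differ by a
set of area $O(c/N)$. Also $\nabla S^A_1F_j=O(N^{1/2})$, because
$\|\widehat{F_j}\|_1\les N^{1/2}$. For small $c$ we conclude that
\begin{equation*}
  |S^A_1F_j(x)|\gtrsim N^{1/2}\qquad\text{if }|A-A_j|\le c/N,\ |x|\le c .
\end{equation*}

Let $F=\sum_jF_j(\cdot-x_j)$. The functions $S^A_1F_j$ tend to zero at
infinity, uniformly in $A$, since their Fourier transforms form a compact
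subset of $L^1$. If the points $x_j$ are far enough apart, and $\Omega$
contains all the balls $B(x_j,c)$, we therefore have
\begin{equation*}
  \|F\|_p\les N^{4/p},\qquad\|S^A_1F\|_{L^p(\Omega)}\gtrsim N^{1/2}
\end{equation*}
for all the matrices $A$ under consideration. Since $p>8$, this gives
\eqref{eq:badR} for large $N$. \qed

\section{Applications}\label{sec:appl}

\subsection{Spherical summation after a linear change of variables}

Let $p$ be in the range \eqref{eq:herz}. The kernel of $S^A_R$ on $\R^n$
belongs to $L^{p'}$, so $S^A_Rf$ is defined for every $f\in L^p(\R^n)$,
and \eqref{eq:main} extends to such $f$ by Fatou's lemma. Schwartz
functions with compact spectrum are dense, so \eqref{eq:conv} holds on
$\R^n$ for almost every $A$. For $G\in GL_n(\R)$ we have
\begin{equation*}
  S^{I}_R(f\circ G)=(S^{GG^T}_Rf)\circ G,
\end{equation*}
where $I$ is the identity matrix, and $G\mapsto GG^T$ is a submersion.
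Hence \emph{for every $f\in L^p(\R^n)$, the usual spherical partial
integrals of $f\circ G$ converge in $L^p$ for almost every $G$.} In this
sense the disc conjecture holds almost everywhere on each orbit of the
linear group.

\subsection{Multipliers of bounded variation}

On $\R^n$, a function $\varphi$ of bounded variation satisfies
$\varphi(L_A)=\varphi(\infty)-\int_0^\infty S^A_R\,d\varphi(R)$. For
$p_*<p<p^*$ and Schwartz $f$, Theorem \ref{the:second} therefore gives
\begin{equation*}
  \int_\cA\ \sup_\varphi\|\varphi(L_A)f\|_p^q\,dA\les\|f\|_p^q,
\end{equation*}
where the supremum is over all $\varphi$ with
$\|\varphi\|_\infty+\operatorname{Var}\varphi\le1$. This class is dilation
invariant. We thus obtain an averaged form of the case $t=0$ of
\eqref{eq:BDN}, uniform in $\theta$, for discontinuous cutoffs.

\subsection{Rotations of a fixed ellipse}

Let $n=2$ and $4/3<p<4$. By the Carleson--Sjölin theorem \cite{CS,Cor79},
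the operator $T^{A,R}_N$ has norm $O(N^\ep)$ on $L^{4/3}$ and on $L^4$,
uniformly in $R$ and $A\in\cA$. Proposition \ref{pro:sum} then applies to
every measure satisfying \eqref{eq:slab}.

Let $A_\phi$ be the rotation by the angle $\phi$ of a matrix in $\cP$ which
is not a multiple of the identity. For unit vectors $v,w$,
\begin{equation*}
  \bra{A_\phi v,w}=c_0\,v\cdot w+c_1\cos(2\phi-\phi_0),
\end{equation*}
where $c_1\ne0$ is independent of $v,w$. The set where this is at most
$\delta$ in modulus is covered by $O(1)$ arcs of length $O(\delta^{1/2})$.
So every Frostman measure of positive exponent in the variable $\phi$
satisfies \eqref{eq:slab}. As in Subsection \ref{sub:proof}, it follows
that for each $f\in L^p(\T^2)$ the partial sums over the dilates of a
rotated noncircular ellipse converge in $L^p$, \emph{for all angles
outside a set of Hausdorff dimension zero}.

\subsection{Bochner--Riesz means}

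The kernel of $T^{A,R}_N$ has $L^1$ norm $O(N^{(n-1)/2})$. We interpolate
this bound with Proposition \ref{pro:layer}, sum over the layers, and
repeat Steps 4 and 5 of the proof of Proposition \ref{pro:sum}. This shows
that for $f\in L^p(\T^n)$ the means $(1-L_A/R)_+^\delta f$ converge to $f$
in $L^p$ for almost every $A$, provided that
\begin{equation*}
  \delta>n\Big(\frac1p-\frac12\Big)-\frac12,\quad1\le p\le p_*,
  \qquad\text{or}\qquad
  \delta>\frac12-\frac4p,\quad n=2,\ 8\le p<\infty .
\end{equation*}
For a fixed metric in the plane, the critical index for $p\ge4$ is
$1/2-2/p$.

\subsection{The Schr\"odinger equation with $L^p$ data}

Apply Proposition \ref{pro:schr}, rescaled, to the Littlewood--Paley
pieces of $f$. For fixed $t$ and $2\le p<\infty$ we obtain
\begin{equation*}
  \Big(\int_\cA\|e^{-itL_A}f\|_p^p\,dA\Big)^{1/p}\les_t\|f\|_{W^{\sigma,p}},
  \qquad\sigma>2s(p).
\end{equation*}
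For a fixed metric the sharp loss is $2n(1/2-1/p)$ derivatives (see
\cite{CDLY} and the references there). On average, an arbitrarily small
loss suffices for $2\le p\le4$, in every dimension.

\end{document}
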